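\documentclass[10pt]{amsart}
\usepackage{amssymb,slashed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\p{\partial}\def\nab{\nabla}\def\sn{\slashed\nabla}
\def\la{\lambda}\def\La{\Lambda}\def\ep{\epsilon}\def\om{\omega}\def\a{\alpha}
\def\les{\lesssim}\def\Up{\Upsilon}\def\Lb{\underline L}\def\tr{\operatorname{tr}}
\def\bH{\mathbf H}\def\bB{\mathbf B}\def\bT{\mathbf T}\def\bK{\mathbf K}
\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}\def\H{\mathcal H}
\def\N{\mathcal N}\def\P{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\X{\mathcal X}\def\Z{\mathcal Z}\def\hh{\mathfrak h}

\begin{document}
\title[Endpoint local well-posedness]{Endpoint local well-posedness of quasilinear wave equations in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

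\begin{abstract}
Quasilinear wave equations in $\R^{1+3}$ are locally well-posed in $H^s$ for $s>2$, by work of Smith--Tataru and of Wang, and in general not in $H^2$, by work of Lindblad. We prove local well-posedness in the endpoint Besov space $B^2_{2,1}$. The index $1$ cannot be increased, and the solution is unique in $L^\infty_tH^2$. At this regularity the $L^2_tL^\infty_x$ Strichartz estimate is false even in flat space. We replace it by an $L^2$ estimate along causal curves, which holds without loss and still controls the energy.
\end{abstract}
\maketitle

\section{\bf Introduction}

This paper concerns the Cauchy problem for
\begin{equation}\label{wave}
g^{\a\beta}(\phi)\p_\a\p_\beta\phi=\N^{\a\beta}(\phi)(\p_\a\phi,\p_\beta\phi)
\end{equation}
in $\R^{1+3}$. The unknown may be vector valued. The symmetric matrix $g^{\a\beta}$ and the bilinear maps $\N^{\a\beta}$ depend smoothly on $\phi$. We assume that $g^{00}=-1$ and that $g^{ij}+g^{0i}g^{0j}$ is positive definite. The equation treated in \cite{W} is the scalar case with $g^{0i}=0$.

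We write $\p=(\p_t,\nab)$ and $\phi[t]=(\phi(t),\p_t\phi(t))$. The letters $\la,\mu,\nu,\La$ denote dyadic numbers $\ge1$, and $f_\la=P_\la f$ is the inhomogeneous Littlewood--Paley decomposition in $x$. Let $\bH^s=H^s\times H^{s-1}$ and $\bB^s=B^s_{2,1}\times B^{s-1}_{2,1}$, so that $\|f\|_{\bB^s}=\sum_\la\|f_\la\|_{\bH^s}$.

\begin{theorem}[Main Theorem]\label{main}
For every $M_0>0$ there are $T_*,M_1>0$ with the following property. If $\|\phi[0]\|_{\bB^2}\le M_0$, then \eqref{wave} has a solution on $I_*=[-T_*,T_*]$ with $\phi[\cdot]\in C(I_*;\bB^2)$ and $\sup_{I_*}\|\phi[t]\|_{\bB^2}\le M_1$. Moreover:
\begin{enumerate}
\item[(i)] It is the only solution with these data and $\phi[\cdot]\in L^\infty(I_*;\bH^2)$.
\item[(ii)] The map $\phi[0]\mapsto\phi[\cdot]$ is continuous from this ball of $\bB^2$ to $C(I_*;\bB^2)$.
\item[(iii)] If $\phi[0]\in\bH^s$ with $s>2$, then $\phi[\cdot]\in C(I_*;\bH^s)$, with a bound depending only on $s$, $M_0$ and $\|\phi[0]\|_{\bH^s}$.
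\item[(iv)] $\|\p\phi\|_{L^2_{I_*}L^\infty_x}\le M_1\sum_\la(\log2\la)^{1/2}\|P_\la\phi[0]\|_{\bH^2}$.
\end{enumerate}
\end{theorem}

Since $\bH^s\subset\bB^2$ for $s>2$, this contains the main theorem of \cite{W}. An adaptation of Lindblad's example \cite{L1} shows that the space is sharp.

\begin{theorem}\label{sharp}
For the equation $(-\p_t^2+\Delta)\phi=-(\p_t\phi-\p_1\phi)^2$ there is a sequence of $C_c^\infty$ data whose smooth solutions have lifespans tending to zero, while the data tend to zero in $B^2_{2,q}\times B^1_{2,q}$ for every $q>1$, and in $\log(2+|D|)^{-1/2}\bH^2$.
\end{theorem}

In particular, the norm of $\log(2+|D|)^{-a}\bH^2$ controls the lifespan of smooth solutions for all equations \eqref{wave} exactly when $a>\frac12$.

\subsection{Review of history}
Energy estimates give well-posedness for $s>\frac52$ \cite{HKM}. Strichartz estimates for rough metrics lowered this to $s>\frac94$ \cite{BC} and then to $s>\frac{13}6$ \cite{Ta}. By using that the metric itself solves a wave equation, Klainerman and Rodnianski reached $s>2+\frac{2-\sqrt3}2$ \cite{KR1}, and $s>2$ for the Einstein vacuum equations \cite{KR2}. Smith and Tataru \cite{ST} obtained $s>2$ in general with wave packets, and Wang \cite{W} gave a proof by vector fields. Counterexamples in $H^2$ are due to Lindblad \cite{L1,L2} and Ettinger--Lindblad \cite{EL}. The known results at or below $H^2$ rely on symmetry \cite{HWY,CW} or on null structure \cite{KRS,AIT}. We know of no earlier result beyond the range $s>2$ for general equations and data.

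Both \cite{ST} and \cite{W} close the energy estimates by bounding $\|\p\phi\|_{L^2_tL^\infty_x}$. This cannot be done in $\bB^2$, because the endpoint Strichartz estimate fails even for frequency localized free waves \cite{MS}.

\subsection{Bootstrap assumptions}
In Section \ref{sec3} we localize, as in \cite{ST}, to the following situation. The matrix $g(0)$ is the Minkowski metric $\mathbf m$, and the data are in $C_c^\infty$ with $\|\phi[0]\|_{\bB^2}\le\ep_0$. Fix a cutoff $0\le\eta\le1$ in $C_c^\infty(-1,1)$ equal to $1$ on $I'=[-\frac12,\frac12]$. We replace $g^{\a\beta}$ by $\mathbf m^{\a\beta}+\eta(t)(g^{\a\beta}-\mathbf m^{\a\beta})$ and $\N$ by $\eta(t)\N$, and study this \emph{truncated equation} on $I=[-1,1]$. Its metric is flat near $t=\pm1$. With $G^{i0}=2g^{i0}$ and $G^{ij}=g^{ij}$, let
\[
\Box=g^{\a\beta}\p_\a\p_\beta=-\p_t^2+G^{i\a}\p_i\p_\a,\qquad \P=-\p_t^2+\p_iG^{i\a}\p_\a .
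\]
A \emph{causal curve} is a Lipschitz curve $\Up(t)=(t,x(t))$ with $g(\dot\Up,\dot\Up)\le0$. We set
\[
\|f\|_\C=\sup_{\Up\text{ causal}}\|f\circ\Up\|_{L^2(I)},\qquad
\|\psi\|_\cS=\sup_{I}\|\psi[t]\|_{\bH^1}+\|\Box\psi\|_{L^2(I\times\R^3)} .
\]

For $\om\in\mathbb S^2$, $\rho\in\R$ and $y\in\om^\perp\simeq\R^2$, let $(t,x(t,y))$ be the null geodesic with $x=(t+\rho)\om+y$ near $t=-1$. These geodesics sweep out the \emph{null plane} $\H_{\om,\rho}$. We view functions on it as functions of $(t,y)$. Let $\{\hh_J\}$ be the Haar basis of $L^2(I)$, indexed by the dyadic subintervals of $I$; the constant function is indexed by a second copy of $I$. Put
\[
\B=B^1_{2,1}(\R^2),\qquad f_J=\int_If\,\hh_J\,dt,\qquad \|f\|_\X^2=\sum_J\|f_J\|_\B^2 .
\]
With
\[
a_\la=\la\|\phi_\la\|_\cS,\qquad b_\la=\la\|\phi_\la\|_\C+\|\p\phi_\la\|_\C+\la^{-1}\|\nab^2\phi_\la\|_\C,
\]
our bootstrap assumption on a smooth solution of the truncated equation is
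\begin{equation}\label{BA}\tag{\bf BA}
\sum_\la(a_\la+b_\la)+\sup_{\om,\rho}\|(\phi,\p\phi,\p_{t,y}\dot x)\|_\X\le\ep .
\end{equation}
Here $\ep$ is a small constant. Implicit constants depend only on bounds for finitely many derivatives of the coefficients of \eqref{wave}. Let
\[
d_\la=\|P_\la\phi[0]\|_{\bH^2},\qquad d_\la^*=\sum_\mu\min(\mu/\la,\la/\mu)^{3/4}d_\mu .
\]

\begin{theorem}[Main estimate]\label{mainest}
Under \eqref{BA} we have $a_\la+b_\la\les d^*_\la$, and the left side of \eqref{BA} is $\les\ep_0+\ep^2$.
\end{theorem}

\subsection{Scheme of reductions}
The proof has three parts.

\smallskip\noindent$\bullet$ \emph{Reduction to causal curves.} The supremum of $\int|\p g|$ over all causal curves ending at a point is a weight of the kind used by Alinhac \cite{Al}. It shows that $\|\p g\|_\C$ controls the energy. The main task is then the lossless bound $\|v\|_\C\les\|v\|_\cS$ for frequency localized $v$. For the flat equation, a trace estimate on timelike trajectories appears in \cite{Ho}. Here we must allow curves that are null or nearly null.

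\smallskip\noindent$\bullet$ \emph{Curves close to a null plane.} A wave of frequency $\la$ restricted to a null plane has tangential frequency $\nu$ coupled to time frequency $\nu^2/\la$. This gives a trace estimate in $\X$, related to the sharp trace theorems of \cite{KR3}. It controls the geometry of null planes, and also the waves on any causal arc within distance $\la^{-1}$ of a null plane.

\smallskip\noindent$\bullet$ \emph{Summation over arcs.} We cut a causal curve into such arcs. Up to a bounded error, different arcs are influenced by essentially disjoint shells of the data. This comes from a Kirchhoff--Sobolev formula whose error is bounded by the flux, as in \cite{KR4,KR5}.

\smallskip
We also use the renormalized expansion of \cite{KR1,W}, the null planes of \cite{ST}, and frequency envelopes \cite{Tao}. For uniqueness we prove an $L^2_tL^\infty_x$ bound with a square root logarithmic loss, by an estimate for intersections of spheres in the spirit of \cite{KW}, and then run an Osgood type argument.

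Section \ref{sec2} contains the energy estimates. Section \ref{sec3} reduces Theorems \ref{main} and \ref{mainest} to dyadic estimates, which are proved in Sections \ref{sec4}--\ref{sec6}. Appendix \ref{appA} collects the properties of $\X$, and Appendix \ref{appB} proves Theorem \ref{sharp}.

\section{\bf Energy estimates and estimates for the metric}\label{sec2}

Except in Section \ref{sec32}, we assume \eqref{BA} and take all functions in $C^\infty(I;H^\infty)$. In particular $\|\phi\|_{L^\infty}+\|\p g\|_\C\les\ep$. A function \emph{has frequency $\la$} if its spatial Fourier transform is supported in $\langle\xi\rangle\approx\la$. We write $f^y(t,x)=f(t,x+y)$, and $k_\la$ denotes any kernel $\la^3k(\la\,\cdot)$ with $k$ Schwartz. Let $\bT=-g^{0\a}\p_\a$ be the unit normal of the slices $\Sigma_t$, and let $h$ be their induced metric. For an interval $J\subset I$ define
\[
\|f\|_{Y(J)}=\sup\big\{\|Vf\|_{L^2(J\times\R^3)}:\ V\text{ bounded and Lipschitz},\ \|V\|_\C\le1\big\},
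\]
and let $Y=Y(I)$.

\begin{lemma}\label{energy}
For $t_0\in J$,
\[
\sup_J\|\psi[t]\|_{\bH^1}+\|\p\psi\|_{Y(J)}\les\|\psi[t_0]\|_{\bH^1}+\|\Box\psi\|_{L^1_JL^2_x},
\]
and the same holds with $\P$ in place of $\Box$. The proof uses only uniform hyperbolicity and a bound for $\|\p g\|_\C$, not its smallness.
\end{lemma}

\begin{proof}
Consider $t\ge t_0$. Given $V$, let $w(t,x)$ be the supremum of $\int_{t_0}^t(V^2+C|\p g|)\circ\Up$ over causal curves ending at $(t,x)$. Then $0\le w\les1$. Causal curves are the solutions of $\dot x^i=\bT^i+(h^{-1/2}\sigma(t))^i$ with $\sigma$ measurable and $|\sigma|\le1$, so $w$ is Lipschitz. Prolonging curves in every causal direction gives
\[
\bT w-|\nab w|_h\ge V^2+C|\p g|\quad\text{a.e.}
\]
Let $\mathcal E=\frac12(|\bT\psi|^2+|\nab\psi|_h^2)$. The multiplier $e^{-w}\bT$ yields
\[
\frac d{dt}\int e^{-w}\mathcal E+\int e^{-w}\big(\mathcal E\,\bT w-\bT\psi\,h(\nab w,\nab\psi)\big)\le C'\int e^{-w}\big(|\Box\psi||\p\psi|+|\p g|\,\mathcal E\big).
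\]
The bracket on the left is at least $(V^2+C|\p g|)\mathcal E$. Take $C>C'$ and integrate. Finally, $(\P-\Box)\psi=O(|\p g||\p\psi|)$ is absorbed in the same way.
\end{proof}

A translate of a causal curve need not be causal. The next lemma compensates for this. Let $\|w\|_{Y_\la}=\sup_y\langle\la y\rangle^{-1}\|w^y\|_Y$.

\begin{lemma}\label{transl}
If $v$ has frequency $\la$, then $\|\p v\|_{Y_\la}\les\|v\|_\cS$ and $\|v^y\|_\cS\les\langle\la y\rangle^2\|v\|_\cS$. In particular $\|k_\la*v\|_\cS\les\|v\|_\cS$.
\end{lemma}

\begin{proof}
Let $n$ be the supremum of $\|\p v^y\|_{Y(J)}$ over all $y$ and $J$ with $|J|\le\langle\la y\rangle^{-2}$. It is finite, since vertical lines are causal and so $\|f\|_Y\le\|f\|_{L^2_xL^\infty_t}$. Subdividing $J$, we get for all $y$ and $J$
\[
\|\p v^y\|_{Y(J)}\les(1+|J|^{1/2}\langle\la y\rangle)\,n.
\]
We have $\Box v^y=(\Box v)^y+(G-G^y)\nab\p v^y$. Write $G^y-G=\int_0^1y\cdot\nab G^{\theta y}d\theta$ and $\nab\p v=\la k_\la*\p v$, and use the translation invariance of $L^2$. The last term is then bounded in $L^2(J\times\R^3)$ by
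\[
C\ep\,\la|y|\,(1+|J|^{1/2}\langle\la y\rangle)\,n .
\]
For $|J|\le\langle\la y\rangle^{-2}$ its $L^1_JL^2_x$ norm is therefore $\les\ep n$. Lemma \ref{energy} gives $n\les\|v\|_\cS+\ep n$, and the assertions follow with $J=I$.
\end{proof}

Let $c_\nu=\sum_\mu\min(\mu/\nu,\nu/\mu)\,b_\mu$. Then $\sum c_\nu\les\ep$. Since $\phi$ is smooth, $\sum\nu^{1/2}c_\nu$ is finite.

\begin{lemma}\label{comm}
If $w$ has frequency $\la$ and $\|w\|_{Y_\la}\le1$, then in $L^2(I\times\R^3)$
\[
\|[P_\nu,G]w\|+\nu^{-1}\|\nab[P_\nu,G]w\|\les\begin{cases}\ep/\la,&\nu\les\la,\\ c_\nu/\nu,&\nu\gg\la.\end{cases}
\]
\end{lemma}

\begin{proof}
By translation invariance, $\|(k_\mu*f)w\|\les\|f\|_\C$ whenever $\mu\gtrsim\la$.

For $\nu\approx\la$, write $[P_\nu,G]w=\int k_\nu(y)(G^y-G)w^y\,dy$ and argue as in Lemma \ref{transl}. For the gradient use $\nab[P_\nu,G]=[P_\nu,\nab G]+[P_\nu,G]\nab$.

In the other cases $[P_\nu,G]w=P_\nu(Gw)$. If $\nu\ll\la$, only $G_{\approx\la}=\la^{-1}k_\la*\nab G$ contributes, which gives $\ep/\la$. If $\nu\gg\la$, only $G_{\approx\nu}$ contributes, and
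\[
G_\nu=P_\nu\big(G(\phi)-G(\phi_{\le\nu})\big)+\nu^{-2}k_\nu*\nab^2G(\phi_{\le\nu}).
\]
Here $\|G(\phi)-G(\phi_{\le\nu})\|_\C\les\sum_{\mu>\nu}b_\mu/\mu$. Since $\|\nab\phi_{\le\mu}\|_{L^\infty}\les\mu^{1/2}$, also $\|\nab^2G(\phi_{\le\nu})\|_\C\les\sum_{\mu\le\nu}\mu b_\mu$. This gives $c_\nu/\nu$.
\end{proof}

\begin{lemma}\label{linear}
Let $\P\psi=0$, $s\in I$, $E_\la=\|\psi_\la\|_\cS$ and $D_\la=\|\psi_\la[s]\|_{\bH^1}$.
\begin{enumerate}
\item[(a)] $\sum E_\la\les\sum D_\la$ and $\sum\la^{-1/2}E_\la\les\sum\la^{-1/2}D_\la$.
\item[(b)] If $0<m_\la\le m_{2\la}\le2m_\la$, then $\sum m_\la E_\la\les\sum m_\la D_\la+\big(\sum m_\la c_\la\big)\sum D_\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\P\psi_\nu=-\p_i[P_\nu,G^{i\a}]\p_\a\psi$. The three preceding lemmas give
\[
E_\nu\les D_\nu+\ep\sum_{\la\gtrsim\nu}\frac\nu\la E_\la+c_\nu\sum_{\la\le\nu}E_\la .
\]
Multiply by the weight and sum. In (a) both sums are absorbed. In (b) the first is absorbed and the second is bounded by (a).
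\end{proof}

\begin{lemma}\label{duhamel}
Let $\|\cdot\|_*$ be a seminorm for which the cutoffs $1_{\{t>s\}}$ are uniformly bounded. Suppose that $\|\psi\|_*\le A\|\psi[s]\|_{\bB^1}$ whenever $\P\psi=0$ and $s\in I$. Then every $v$ of frequency $\la$ satisfies
\[
\|v\|_*+\la^{-1}\|\p v\|_*\les A\|v\|_\cS .
\]
\end{lemma}

\begin{proof}
Let $\|v\|_\cS=1$. By Lemma \ref{comm}, $\|\P v\|_{L^2_tB^0_{2,1}}\les1$. Duhamel's formula bounds $v$, and the same applies to $\nab v$ by Lemma \ref{transl}.

For $v_0=\p_tv$ take $P'=\sum_{\nu\approx\la}P_\nu$ with $P'v=v$, and put $v_1=P'\p_i(G^{i\a}\p_\a v)$. Then
\[
\p_tv_0=v_1+F_0,\qquad \p_tv_1=\p_i(G^{ij}\p_jv_0+G^{i0}v_1)+F_1,
\]
where
\[
F_0=-P'\P v,\qquad F_1=\p_i\big(P'(\p_tG^{i\a}\p_\a v)+[P',G^{i\a}]\p_\a v_0+G^{i0}F_0\big).
\]
For $F_0=F_1=0$ this system is $\P v_0=0$. Clearly $(v_0,v_1)$ is $O(\la)$ in $L^\infty_t\bB^1$, and $F_0$ is $O(\la)$ in $L^2_tB^1_{2,1}$.

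In the commutator write $\p_tv_0=v_1+F_0$. The functions $\nab v_0$ and $v_1$ are $O(\la)$ in $Y_\la$, so Lemma \ref{comm} applies to them. For the terms with $F_0$, note that $G$ is a bounded multiplier on $B^1_{2,1}(\R^3)$, because $\phi\in L^\infty_tB^2_{2,1}$. Hence $F_1$ is $O(\la)$ in $L^2_tB^0_{2,1}$. Duhamel's formula for the system bounds $v_0$.
\end{proof}

\section{\bf Reduction to dyadic estimates}\label{sec3}

\begin{theorem}[Dyadic estimates]\label{dyadic}
Assume \eqref{BA}.
\begin{enumerate}
\item[(i)] If $v$ has frequency $\la$, then $\|v\|_*+\la^{-1}\|\p v\|_*\les\|v\|_\cS$. Here $\|\cdot\|_*$ is any of $\|\cdot\|_\C$, the $\X$ norm on a null plane, and $(\log2\la)^{-1/2}\|\cdot\|_{L^2_{I'}L^\infty_x}$.
\item[(ii)] If $\P\psi=0$, $s\in I$ and $\La\ge2$, then $\|\psi_{\le\La}\|_{L^2_{I'}L^\infty_x}\les(\log\La)^{1/2}\|\psi[s]\|_{\bH^1}$.
\end{enumerate}
\end{theorem}

Sections \ref{sec4}--\ref{sec6}, where this is proved, do not use the rest of this section.

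\subsection{Proof of Theorem \ref{mainest} assuming Theorem \ref{dyadic}}
Theorem \ref{dyadic}, Lemma \ref{transl} and Bernstein's inequality give $b_\mu\les a_\mu$ and, for $k\le2$,
\begin{equation}\label{three}
\|\nab^k\p\phi_\mu\|_\C+\mu\|\nab^k\p\phi_\mu\|_{Y_\mu}+\mu^{-1/2}\|\nab^k\p\phi_\mu\|_{L^\infty}\les\mu^ka_\mu .
\end{equation}
Let $\N[\phi]$ denote the right side of the equation. Then
\[
\Box\phi_\la=P_\la\big(\N[\phi]-\N[\phi_{\le\la}]\big)+P_\la\N[\phi_{\le\la}]-[P_\la,G^{i\a}]\p_i\p_\a\phi .
\]
We estimate the three terms in $L^2(I\times\R^3)$. First,
\[
|\N[\phi]-\N[\phi_{\le\la}]|\les(|\p\phi|+|\p\phi_{\le\la}|)|\p\phi_{>\la}|+|\p\phi_{\le\la}|^2|\phi_{>\la}| .
\]
Placing the high frequency factor in $Y$ gives the bound $\ep\sum_{\mu>\la}a_\mu/\mu$.

Next, $\nab^2\N[\phi_{\le\la}]$ is a sum of products, with bounded coefficients, of at least two factors $\nab^{k_i}\p\phi_{\mu_i}$ with $\sum(k_i+1)=4$. Place the factor of highest frequency $\mu$ in $Y$, another in $\C$, and the rest in $L^\infty$. By \eqref{three} we get $\ep\sum_{\mu\le\la}\mu a_\mu$. So the second term is $\les\ep\la^{-2}\sum_{\mu\le\la}\mu a_\mu$; for $\la=1$ this is immediate.

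By Lemma \ref{comm} the third term is $\les\ep\sum_{\mu\gtrsim\la}a_\mu/\mu+\ep c_\la/\la$. Lemma \ref{energy} now yields
\[
a_\la\les d_\la+\ep\sum_\mu\min(\mu/\la,\la/\mu)\,a_\mu ,
\]
and hence $a_\la\les d_\la^*$. Theorem \ref{dyadic} then gives $\|(\phi,\p\phi)\|_\X\les\ep_0$. Lemma \ref{planes}(c) below gives $\|\p_{t,y}\dot x\|_\X\les\ep_0+\ep^2$. \qed

\subsection{Proof of Theorem \ref{main}}\label{sec32}
We use the classical theory for $s>\frac52$ \cite{HKM}: smooth solutions depend continuously on their data, have finite speed of propagation, and persist with all $\bH^s$ norms controlled as long as $\p\phi\in L^1_tL^\infty_x$.

\smallskip\noindent\emph{Step 1: small smooth data.} Fix $\ep$ small and $\ep_0\ll\ep$. Consider the truncated equation with data $\theta\phi[0]$, $0\le\theta\le1$. While a smooth solution exists on $I$, the left side of \eqref{BA} is continuous in $\theta$. For the $\C$ norms this follows from the description of causal curves in the proof of Lemma \ref{energy}. By Theorem \ref{mainest}, the set of $\theta$ for which a smooth solution exists and satisfies \eqref{BA} is open. It is closed, because $a_\la\les d^*_\la$ gives uniform bounds in $\bH^s$ for $s<\frac{11}4$. So \eqref{BA} and Theorems \ref{mainest} and \ref{dyadic} hold for $\theta=1$.

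\smallskip\noindent\emph{Step 2: large smooth data.} Let $\phi[0]\in H^\infty$ with $\|\phi[0]\|_{\bB^2}\le M_0$. Constants may now depend on $M_0$. Cover $\R^3$ by balls $B_j$ of radius $\varrho$ with centers $x_j$ on a lattice, and take a subordinate partition of unity $\zeta_j$. Let $\bar\phi_j$ be the mean of $\phi(0)$ on $B_j$. A change of variables
\[
t'=t/\varrho,\qquad x'=(A_j(x-x_j)+tA'_j)/\varrho,
\]
with $A_j^{\pm1}$ and $A_j'$ uniformly bounded, turns $g(\bar\phi_j)$ into a multiple of $\mathbf m$. In these variables, cut off the data of $\phi-\bar\phi_j$ outside a large fixed ball. By scaling, the Poincar\'e inequality and $\dot B^1_{2,1}\subset L^6$, the result has $\bB^2$ norm $\les\varrho^{1/2}$. Fix $\varrho$ so that Step 1 applies, and call the solutions $\phi^j$.

Let $T_*$ be a small multiple of $\varrho$. By finite speed of propagation, the classical solution equals $\bar\phi_j+\phi^j$ on $I_*\times2B_j$, and therefore exists on $I_*$. Every causal curve stays in one of these cylinders. The localizing and patching maps are bounded between $\bH^s$ and $\ell^2_j\bH^s$ for $s=1$ and $s=3$. So they move frequency $\mu$ to frequency $\la$ with a factor $\min(\mu/\la,\la/\mu)$ in $\bH^2$. The constants contribute $\|\sum\zeta_j\bar\phi_j\|_{H^3}\les\|\phi(0)\|_{L^2}$. Summing the local bounds in $\ell^2_j$, we obtain (iv) and
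\begin{equation}\label{env}
\|P_\la\phi[t]\|_{\bH^2}\les d_\la^*,\qquad \|\p\phi\|_\C\les1 .
\end{equation}
Thus Lemma \ref{energy} holds for $g(\phi)$ on $I_*$. Apply Theorem \ref{dyadic}(ii) and Duhamel's formula to each $\zeta_jw$, use Bernstein's inequality above frequency $\La$, and sum in $\ell^2_j$. For $t_0\in J\subset I_*$ this gives
\begin{equation}\label{logstr}
\|w\|_{L^2_JL^\infty_x}\les(\log\La)^{1/2}\big(\|w[t_0]\|_{\bH^1}+\|\Box w\|_{L^1_JL^2_x}\big)+\La^{-1/2}\|w\|_{L^2_JH^2}.
\end{equation}

\smallskip\noindent\emph{Step 3: stability.} Let $\phi$ be as in Step 2. Let $\tilde\phi$ be any solution with $\|\tilde\phi[t]\|_{\bH^2}\le M$ on $I_*$, and put $w=\tilde\phi-\phi$. We claim that
\begin{equation}\label{holder}
\sup_{I_*}\|w[t]\|_{\bH^1}\les\|w[0]\|_{\bH^1}^\theta ,
\end{equation}
where $\theta>0$ and the constant depend only on $M_0$ and $M$.

The equations give $\|\p^2w\|_{L^\infty_tL^2_x}\les1$. By mollification, Lemma \ref{energy} and \eqref{logstr} apply to $w$. With $\Box$ the operator of $g(\phi)$,
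\[
|\Box w|\les|w|\big(|\nab\p\tilde\phi|+|\p\tilde\phi|^2\big)+|\p\phi||\p w|+|\p w|^2 .
\]
Integrating by parts in $\int(\p_\a w)^4$ over $J\times\R^3$, for each component of $w$, gives
\[
\|\p w\|_{L^4}^4\les\|w\|_{L^2_JL^\infty_x}\|\p w\|_{L^4}^2+\sup_J\|w\|_{L^\infty_x}\|\p_tw\|_{L^3_x}^3 .
\]
The last term is $\les\sup_J\|w[t]\|_{\bH^1}^2$, by interpolation with the $\bH^2$ bound. Let $F=\|\Box w\|_{L^1_JL^2_x}$ and $e=\|w[t_0]\|_{\bH^1}$. Lemma \ref{energy} and \eqref{logstr} now give
\[
F\les|J|^{1/2}\big((\log\La)^{1/2}(e+F)+\La^{-1/2}\big).
\]
For $|J|=c/\log\La$ with $c$ small, it follows that $\sup_J\|w[t]\|_{\bH^1}\les e+\La^{-1/2}$. We iterate this over a time $T_0$. If $T_0$ is a small constant, we get
\[
\sup_{|t|\le T_0}\|w[t]\|_{\bH^1}\les\La^{1/4}\big(\|w[0]\|_{\bH^1}+\La^{-1/2}\big).
\]
Optimizing in $\La$ gives \eqref{holder} on $[-T_0,T_0]$ with $\theta=\frac12$. Finitely many repetitions prove the claim.

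\smallskip\noindent\emph{Step 4: rough data.} By \eqref{holder}, the solutions with data $P_{\le\La}\phi[0]$ converge in $C(I_*;\bH^1)$. By \eqref{env} their high frequency tails are uniformly small in $\bB^2$, so they converge in $C(I_*;\bB^2)$. The limit solves \eqref{wave} and inherits (iv), \eqref{holder} and the first bound in \eqref{env}. Now (i) follows from \eqref{holder}. If data converge in $\bB^2$, their sequences $d^*$ converge in $\ell^1$, so \eqref{holder} and \eqref{env} give (ii). Finally, \eqref{env} gives (iii) for $s<\frac{11}4$, and for larger $s$ we use (iv) and the classical theory. \qed

\section{\bf Control of Ricci coefficients}\label{sec4}

Let $\H$ be a null hypersurface with sections $S_t=\H\cap\Sigma_t$ and induced metric $\gamma$. Let $L=\bT+N$ be its generator and $\Lb=\bT-N$. Let $\chi(X,X')=g(D_XL,X')$, with traceless part $\hat\chi$, and let $K$ be the Gauss curvature of $S_t$. The symbol $\bar\p$ denotes derivatives along $L$ and along unit vectors tangent to $S_t$.

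Let $\Phi=|\phi|+|\p\phi|$. We write $\pi$ for any expression linear in $(\phi,\p\phi)$ whose coefficients are smooth functions of $t$, $\phi$, $L$ and, on null planes, of $\p_yx$. The Christoffel symbols, $D_LL$, $D_L\Lb$ and $\chi+\underline\chi$ are of this type. We write $R'$ for curvature components $R(X,X',\cdot,\cdot)$ with $X,X'$ tangent to $\H$. Since $R=d\Gamma+\Gamma\wedge\Gamma$,
\[
|R'|\les|\bar\p\p\phi|+\Phi+\Phi^2 .
\]
In this notation the Riccati, Codazzi and Gauss equations \cite{CK} read
\begin{gather}
\sn_L\chi+\chi^2=\pi\chi+R',\label{riccati}\\
\operatorname{div}\hat\chi=\tfrac12\sn\tr\chi+\pi\chi+R',\qquad K=\tfrac14(\tr\chi)^2-\tfrac12|\hat\chi|^2+\pi\chi+R'.\label{codazzi}
\end{gather}
Both $\Box\psi$ and $\P\psi$ have the form
\begin{equation}\label{nullbox}
-L(\Lb\psi)+\slashed\Delta\psi+\tfrac12\tr\chi\,(L\psi-\Lb\psi)+\pi\,\p\psi .
\end{equation}
With $\Gamma_\a=g_{\a\beta}g^{\mu\nu}\Gamma^\beta_{\mu\nu}$ we have $\mathrm{Ric}_{\a\beta}=-\frac12\Box g_{\a\beta}+\p_{(\a}\Gamma_{\beta)}+\pi\pi$. The equation for $\phi$ gives $\Box g_{\a\beta}=\pi\pi+\pi$. As in \cite{KR1,W}, the trace of the Riccati equation therefore becomes
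\begin{equation}\label{ray}
L(\tr\chi+\Gamma_L)=-|\chi|^2+\pi\tr\chi+\pi\pi+\pi,\qquad \Gamma_L=\Gamma_\a L^\a .
\end{equation}
An affine parameter $s$ on a generator can be normalized so that $\mathbf b=ds/dt=\exp\int\pi\approx1$. For a variation through null geodesics with variation field $Z$,
\begin{equation}\label{conserved}
\mathbf b^{-1}g(L,Z)\ \text{ is constant along each geodesic.}
\end{equation}

\subsection{Null planes}
Let $\A=C^{1/2}(I;\R\oplus\B)$. It is an algebra on which smooth functions act, and it multiplies $\X$ by Lemma \ref{Xlemma}.

\begin{lemma}\label{planes}
\begin{enumerate}
\item[(a)] On each null plane, $\phi$, $\dot x-\om$ and $\p_yx-\mathrm{id}$ are $O(\ep)$ in $\A$. Also $\|\chi\|_{L^\infty_yL^2_t}\les\ep$ and $|\tr\chi|\les\ep+\Phi$.
\item[(b)] For each $\om$, the null planes $\H_{\om,\rho}$ are the level sets of a smooth function $u_\om=-\rho$. It is nondecreasing along causal curves, and $|\p u_\om|\approx-\om\cdot\nab u_\om\approx1$. Every null geodesic lies on a null plane.
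\item[(c)] $\|\p_{t,y}\dot x\|_\X\les\|(\phi,\p\phi)\|_\X+\ep^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\om=(0,0,1)$ and let $e_A=\p_{y^A}x$. The bounds in $\A$ follow by integrating $\p_t\dot x$, $\p_te_A=\p_A\dot x$ and $L\phi$ from $t=-1$, using \eqref{BA} and Lemma \ref{Xlemma}(d). The initial value of $\phi$ is controlled by the trace embedding $H^2(\R^3)\to\B$. So $S_t$ is a graph over $\om^\perp$ with slope $O(\ep)$, and $\|\pi\|_\X\les\|(\phi,\p\phi)\|_\X$.

We have $g(L,L)=g(L,e_A)=0$ and $\p_AL=(0,\p_A\dot x)$. Hence
\begin{equation}\label{divcurl}
g(\p_AL,L)=\pi,\qquad g(\p_AL,e_B)=\chi_{AB}+\pi .
\end{equation}
Thus $\|\chi\|_\X\les\ep$, which bounds $\chi$ in $L^\infty_yL^2_t$. The function $z=\tr\chi+\Gamma_L$ vanishes near $t=-1$. By \eqref{ray} and Lemma \ref{Xlemma},
\[
\|z\|_{L^\infty}\les\ep,\qquad \|z\|_\X\les\|(\phi,\p\phi)\|_\X+\ep^2 .
\]
This proves (a).

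Since $\chi$ is symmetric, \eqref{divcurl} shows that $\p_A\dot x^3$, $\p_1\dot x^2-\p_2\dot x^1$ and $\p_1\dot x^1+\p_2\dot x^2-z$ all have the form $\pi+m\,\p_y\dot x$ with $\|m\|_\A\les\ep$. The Riesz transforms in $y$ are bounded on $\X$. Together with $\p_t\dot x=\pi$, this proves (c).

By \eqref{conserved}, $g(L,\p_\rho x)=\mathbf b\approx1$. So $(\rho,y)\mapsto x$ is a local diffeomorphism for each $t$. It agrees with the flat map outside a compact set, hence it is a diffeomorphism. Moreover $du_\om=-\mathbf b^{-1}g(L,\cdot)$. This gives the properties of $u_\om$. The last assertion follows by extending the geodesic back to $t=-1$.
\end{proof}

\subsection{Null cones}
Let $C_p$ be the future null cone of $p=(t_p,x_p)$. Label its generators $(t,x(t,\om))$ by $\om\in\mathbb S^2$, through $N(p)=h(p)^{-1/2}\om$. Put $r=t-t_p$ and $\Xi=\chi-r^{-1}\gamma$.

\begin{lemma}\label{cones}
On each generator $\|\Xi\|_{L^2_r}\les\ep$. Moreover $\dot x=\om+O(\ep)$, and $r^{-1}(x(t,\om)-x_p)-\om$ is $O(\ep)$ in $C^1(\mathbb S^2)$. In particular the sections are embedded spheres. The corresponding statements hold for past cones.
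\end{lemma}

\begin{proof}
Fix a generator. Let $\chi^0$ be the second fundamental form of the null plane containing it. Choose $s=0$ and $\mathbf b=1$ at $p$, and work in a parallel frame of $L^\perp/L$. The matrix solution of $J_0'=\mathbf b^{-1}\chi^0J_0$, $J_0(0)=\mathrm{id}$, solves the Jacobi equation, and $J_0^TJ_0'$ is symmetric. By reduction of order, the Jacobi matrix of the cone is $J_0M$ with $M=\int_0^s(J_0^TJ_0)^{-1}$. Therefore
\[
\chi=\chi^0+\mathbf b\,J_0^{-T}M^{-1}J_0^{-1}.
\]
The quantities $\mathbf b-1$, $J_0-\mathrm{id}$ and $r^{-1}M-\mathrm{id}$ are bounded by $C\big|\int_0^r(|\chi^0|+\Phi)\big|\les\ep$. So
\[
|\Xi|\les|\chi^0|+r^{-1}\int_0^r(|\chi^0|+\Phi),
\]
and Hardy's inequality applies. The coordinates of $L$, and of the frame chosen tangent to $\Sigma_t$, have derivatives $O(\Phi)$ along the generator. They therefore vary by $O(\ep)$. The remaining claims follow.
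\end{proof}

We use the measure $dt\,d\mu_\gamma$ on $\H$. On a cone it is comparable to $r^2dr\,d\om$.

\begin{lemma}\label{flux}
Let $\H$ be a null plane or a cone. Then $\|\bar\p\psi\|_{L^2(\H)}\les\|\psi\|_\cS$. If $v$ has frequency $\la$ and $\|v\|_\cS\le1$, then
\[
\sup_t\|(\la v,\p v)\|_{L^2(S_t)}+\|\Box v\|_{L^2(\H)}\les\la^{1/2},\qquad \|\bar\p\p v\|_{L^2(\H)}\les\la .
\]
\end{lemma}

\begin{proof}
The first bound is the energy identity for $\bT$ on one side of $\H$. Its error term $\int|\p g||\p\psi|^2$ is controlled by Lemma \ref{energy}.

Each $S_t$ is a union of boundedly many Lipschitz graphs. So $\|f\|_{L^2(S_t)}\les\nu^{1/2}\|f\|_{L^2(\Sigma_t)}$ if $f$ has frequencies $\les\nu$. This bounds $v$ and $\p v$. It also bounds $\Box v$, since $\|P_\nu\Box v\|_{L^2}\les\la/\nu$ for $\nu\gg\la$ by Lemma \ref{comm}.

The first bound applied to $\nab v$ controls $\p^2v(X,X')$ for $X$ tangent to $\H$ and $X'$ tangent to $\Sigma_t$. By symmetry of the Hessian, only $\p^2v(L,\Lb)$ is missing. It equals $\gamma^{AB}\p^2v(e_A,e_B)-\Box v$.
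\end{proof}

\begin{proposition}\label{gradchi}
On every cone, $\|\sn\tr\chi\|_{L^2(C_p)}+\|\sn\pi\|_{L^2(C_p)}\les\ep$.
\end{proposition}

\begin{proof}
Let $\Psi=|\bar\p\p\phi|$, $\Theta=|\Xi|+\Phi$ and $\cR=\Psi+\Theta/r+\Theta^2$. Unlabelled norms are those of $L^2(C_p)$. By Lemma \ref{flux} and \eqref{BA}, $\|\Psi\|\les\ep$. On each generator $\|\Theta\|_{L^2_r}\les\ep$, so $\|\Theta/r\|\les\ep$.

By \eqref{riccati}, $|L\Theta|\les\cR$. Gronwall's inequality for $r^2\Theta^2$ gives
\[
\sup_rr^2\Theta^2\les\ep^2+\ep\|r\Psi\|_{L^2_r}.
\]
Hence $\|\Theta^2\|^2\les\ep^2\int\sup_rr^2\Theta^2\,d\om\les\ep^4$, and so $\|\cR\|\les\ep$. Since $|\sn\pi|\les\cR$, this bounds $\sn\pi$.

By \eqref{codazzi}, $K=r^{-2}+O(\cR)$ and $\operatorname{div}\hat\chi=\frac12\sn\tr\chi+O(\cR)$. On each section we have the Bochner identity
\[
\int|\sn\hat\chi|^2+2K|\hat\chi|^2=2\int|\operatorname{div}\hat\chi|^2 .
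\]
With $z=\tr\Xi+\Gamma_L$, and since $|\hat\chi|^2\les\cR$, it gives
\begin{equation}\label{bochner}
\|\sn\Xi\|\les\|\sn z\|+\ep .
\end{equation}
Equation \eqref{ray} becomes $Lz+\frac2rz=-|\Xi|^2+\pi(r^{-1}+\tr\Xi+\pi+1)$. Commuting with $\sn$,
\[
\big|\sn_L\sn z+\tfrac3r\sn z\big|\les\cR/r+\Theta\,(|\sn\Xi|+\cR).
\]
The metric is smooth, so $\sn\Xi$ and $\sn z$ are $O(1/r)$ at the vertex and all norms are finite. Integrating from the vertex,
\[
r|\sn z|\les\frac1r\int_0^rr'\cR\,dr'+\ep\,\|r(|\sn\Xi|+\cR)\|_{L^2_r}.
\]
Hardy's inequality gives $\|\sn z\|\les\ep+\ep\|\sn\Xi\|$. Combine this with \eqref{bochner}.
\end{proof}

\section{\bf Trace estimates on null planes}\label{sec5}

Fix a null plane $\H$. Let $H^\sigma_\la$ be the space on $\R^2$ with norm $\|(\la-\Delta)^{\sigma/2}f\|_{L^2}$, and let
\[
\Z^s=H^s(I;H_\la^{1-2s}).
\]
The $\Z^s$ norms are logarithmically convex in $s$, up to constants. This follows by taking the Fourier transform in $y$ and interpolating in $t$.

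\begin{proposition}\label{trace}
Let $v$ have frequency $\la$ and $\|v\|_\cS\le1$. Then $U=v|_\H$ satisfies
\[
\la^{1/8}\|U\|_{\Z^{1/8}}+\la^{-1/8}\|U\|_{\Z^{-1/8}}+\|U\|_\X\les1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the equation on $\H$.} Let $W^0=\Lb v$ and $W=\sqrt{\det\gamma}\,W^0$, and let $\mathfrak a=\sqrt{\det\gamma}\,\gamma^{-1}$. By Lemma \ref{planes}, $\|\mathfrak a-\mathrm{id}\|_\A\les\ep$. In the coordinates $(t,y)$ we have $L=\p_t$. So \eqref{nullbox} and the bound for $\tr\chi$ give
\begin{equation}\label{schr}
\p_tW=\p_A(\mathfrak a^{AB}\p_BU)+F,\qquad |F|\les|\Box v|+|\p v|+|\p\phi||\p v| .
\end{equation}
The products $\p\phi_{\le\la}\p v$ have frequencies $\les\la$ and are $O(1)$ in $L^2(I\times\R^3)$. So they are $O(\la^{1/2})$ in $L^2(\H)$, as are $\Box v$ and $\p v$. By Lemma \ref{flux} and Ladyzhenskaya's inequality, $\|\p\phi_\nu\|_{L^2_tL^4_y}\les\nu^{-1/4}a_\nu$. Hence $\p\phi_{>\la}\p v$ is $O(\la^{1/4})$ in $L^2_tL^{4/3}_y$. Since $L^{4/3}\subset\dot H^{-1/2}$,
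\begin{equation}\label{Fbound}
\|F\|_{L^2_tH_\la^{-\sigma}}\les\la^{(1-\sigma)/2}\qquad\text{for }\sigma\ge\tfrac12 .
\end{equation}

\emph{Step 2: the transversal derivative.} Lemma \ref{flux} gives $\|\p v\|_{H^1_{t,y}}\les\la$, and hence $\|\p v\|_{L^2_yL^\infty_t}\les\la$. The $(t,y)$ derivatives of the components of $\Lb$ and $N$ are $O(\ep)$ in $L^\infty_yL^2_t$. Therefore, with $N_i=h_{ij}N^j$,
\begin{equation}\label{W0}
\|W^0\|_{H^1_{t,y}}+\|N_iW^0\|_{H^1_{t,y}}\les\la,\qquad \|W^0\|_{L^2}\les\la^{1/2}.
\end{equation}
Put $n(s)=\la^{s-1}\|W^0\|_{\Z^s}$ and $n'(s)=\la^{s-1}\|W\|_{\Z^s}$. Then $n(0)\les1$ by \eqref{W0}, and $n'(1)\les1$ by \eqref{schr} and \eqref{Fbound}. By Lemma \ref{Xlemma}(c), $n(s)\approx n'(s)$ for $s=\frac18$ and $s=\frac14$. Convexity gives
\[
n(\tfrac18)^2\les n(\tfrac14)\approx n'(\tfrac14)\les n'(\tfrac18)^{6/7}\approx n(\tfrac18)^{6/7}.
\]
So $n(\frac18)\les1$. By convexity again, $n'(\frac78)\les1$.

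\emph{Step 3: the bound in $\Z^{-1/8}$.} We have
\[
(\la-\Delta_y)U=\la U-\p_tW+F+\p_A\big((\mathfrak a^{AB}-\delta^{AB})\p_BU\big).
\]
In $H^{-1/8}(I;H_\la^{-3/4})$ the first three terms on the right are $O(\la^{1/8})$. This follows from $\|U\|_{L^2}\les\la^{-1/2}$, from $n'(\frac78)\les1$, and from \eqref{Fbound}, respectively. By Lemma \ref{Xlemma}(c) the last term is $O(\ep\|U\|_{\Z^{-1/8}})$, and it is absorbed.

\emph{Step 4: the bound in $\Z^{1/8}$.} For $\la\les1$ it follows from $\|U\|_{H^1_{t,y}}\les1$. Otherwise write $v=\sum\p_iv_i$ with $v_i=\p_i\Delta^{-1}v$, so that $\|v_i\|_\cS\les\la^{-1}$. The vector $\p_i+\frac12N_i\Lb$ is tangent to $\H$. Thus
\[
U=-\tfrac12\sum N_i\Lb v_i+U',\qquad \|U'\|_{L^2}\les\la^{-1},\qquad \|U'\|_{H^1_{t,y}}\les1,
\]
by Lemma \ref{flux} and \eqref{W0}. The sum is $O(\la^{-1/8})$ in $\Z^{1/8}$, by Step 2 applied to $v_i$ and Lemma \ref{Xlemma}(c). For $U'$ use
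\[
\langle\tau\rangle^{1/8}(\la+|\xi|^2)^{3/8}\les\la^{-1/8}(\la+|\tau|+|\xi|).
\]

\emph{Step 5: the bound in $\X$.} We have $\|f\|_\B^2\les\|f\|_{H^{3/4}}\|f\|_{H^{5/4}}$. The Cauchy--Schwarz inequality and \eqref{haar} give $\|U\|_\X^2\les\|U\|_{\Z^{1/8}}\|U\|_{\Z^{-1/8}}$.
\end{proof}

By Lemmas \ref{linear}(a), \ref{duhamel} and \ref{Xlemma}(b), this proves Theorem \ref{dyadic}(i) for the $\X$ norm. We next allow curves on $\H$ that are not generators.

\begin{lemma}\label{curve}
Let $v$ and $U$ be as in Proposition \ref{trace}, and let $y(t)$ be Lipschitz. Then
\[
\|U(t,y(t))\|_{L^2(I)}\les\Big(1+\la\int_I|\dot y|^2dt\Big)^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $m(J)=\int_J|\dot y|^2$, and let $y_J$ be the value of $y$ at the center of $J$. Then
\[
U(t,y(t))=\sum_J\hh_J(t)U_J(y_J)+\sum_J\hh_J(t)\big(U_J(y(t))-U_J(y_J)\big).
\]
By orthonormality the first sum has norm $\les\|U\|_\X$. Since $H^{5/4}(\R^2)\subset C^{1/4}$, for $t\in J$ we have
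\[
|U_J(y(t))-U_J(y_J)|\les\beta_J\,m(J)^{1/8},\qquad \beta_J=|J|^{1/8}\|U_J\|_{H^{5/4}}.
\]
By \eqref{haar} and Proposition \ref{trace}, $\|\beta\|_{\ell^2}\les\la^{1/8}$. So the pairing of the second sum with $f\in L^2(I)$ is at most
\[
C\la^{1/8}\Big(\sum_J|J|\,m(J)^{1/4}\Big(\frac1{|J|}\int_J|f|\Big)^2\Big)^{1/2}.
\]
H\"older's inequality on each dyadic generation gives $\sum_{J\subset J_0}|J|m(J)^{1/4}\les|J_0|m(I)^{1/4}$. By the dyadic Carleson embedding theorem, the pairing is $\les(\la m(I))^{1/8}\|f\|_{L^2}$.
\end{proof}

\begin{proposition}\label{slab}
Let $\Up$ be causal. Suppose that, for some $\om$, the function $u_\om\circ\Up$ increases by at most $\delta$ on an interval $J$. If $v$ has frequency $\la$, then
\[
\|v\circ\Up\|_{L^2(J)}\les(1+\la\delta)^{1/2}\|v\|_\cS .
\]
\end{proposition}

\begin{proof}
Subdividing $J$, we may assume $\delta\le\la^{-1}$. Take the null plane with direction $\om$ through a point of $\Up(J)$. By Lemma \ref{planes}, on $J$ we can write
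\[
\Up(t)=\tilde\Up(t)+\ell(t)\om,\qquad \tilde\Up(t)=(t,x(t,y(t))),\qquad |\ell|\les\la^{-1},
\]
with $y$ and $\ell$ Lipschitz. Let $m=\int_J|\dot y|^2$. If $f$ has frequency $\nu$, then Lemmas \ref{curve} and \ref{transl} and the Sobolev inequality in the variable $\ell'$ give
\begin{equation}\label{maximal}
\Big\|\sup_{|\ell'|\les1/\nu}|f(\tilde\Up+\ell'\om)|\Big\|_{L^2(J)}\les(1+\nu m)^{1/8}\|f\|_\cS .
\end{equation}
So it suffices to prove $\la m\les1$.

We have $\dot\Up=L+Z$ with $Z=\dot y^Ae_A+\dot\ell\,\om$, where $L$ and $e_A$ are taken at $\tilde\Up$. Since $\Up$ is causal, in the metric at $\tilde\Up$
\[
2\dot\ell\,g(L,\om)+|Z|_h^2=g(\dot\Up,\dot\Up)\le C|\phi(\Up)-\phi(\tilde\Up)| .
\]
Divide by $g(L,\om)\approx1$, use $|\dot y|\les|Z|$, and integrate. This gives
\[
m\les\la^{-1}+\int_J|\phi(\Up)-\phi(\tilde\Up)|\,dt .
\]
For $\nu\le\la$, the contribution of $\phi_\nu$ to the integral is $\les\la^{-1}(1+\nu m)^{1/8}a_\nu$, by \eqref{maximal} for $\nab\phi_\nu$. For $\nu>\la$ we estimate the two terms separately and get $\nu^{-1}b_\nu+\nu^{-1}(1+\nu m)^{1/8}a_\nu$. Summing, $\la m\les1+(1+\la m)^{1/8}$. Hence $\la m\les1$.
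\end{proof}

\section{\bf Kirchhoff formula and proof of the dyadic estimates}\label{sec6}

Let $S_p=C_p\cap\Sigma_1$.

\begin{proposition}\label{kirchhoff}
If $\P\psi=0$ and $t_p<1$, then
\[
|\psi(p)|\les\int_{\mathbb S^2}(|\psi|+|\p\psi|)(1,x(1,\om))\,d\om+\|\psi[1]\|_{\bH^1}.
\]
\end{proposition}

\begin{proof}
In \eqref{nullbox} write $\pi\p\psi=\pi_1\Lb\psi+O(\Phi|\bar\p\psi|)$, where $\pi_1$ is of type $\pi$. The area element of the sections is $\mathfrak v\,d\om$. Define $B$ by the second of the formulas
\[
\mathfrak v=r^2\exp\int_0^r\tr\Xi,\qquad B=r\exp\int_0^r\big(\tfrac12\tr\Xi-\pi_1\big).
\]
Then $B\approx r$ and
\[
L(B\Lb\psi)=B\slashed\Delta\psi+\tfrac12B\tr\chi\,L\psi+O(r\Phi|\bar\p\psi|).
\]
Integrate in $dr\,d\om$, and integrate $\slashed\Delta$ by parts on each section. We obtain
\begin{gather*}
4\pi\psi(p)=\int_{S_p}(\psi-B\Lb\psi)\,d\om+O\Big(\iint r|\bar\p\psi|\,Q\,dr\,d\om\Big),\\
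Q=\Phi+r^{-1}\big|\tfrac12B\tr\chi-1\big|+|\sn\log(B/\mathfrak v)| ,
\end{gather*}
where $4\pi$ is the area of $\mathbb S^2$. With $\Theta=|\Xi|+\Phi$ we have
\[
Q\les\Theta+\frac1r\int_0^r\big(\Theta+r'|\sn\tr\chi|+r'|\sn\pi_1|\big)dr' .
\]
Hardy's inequality, Lemma \ref{cones} and Proposition \ref{gradchi} give $\|Q\|_{L^2(dr\,d\om)}\les\ep$. So the error is $\les\ep\|\bar\p\psi\|_{L^2(C_p)}\les\|\psi[1]\|_{\bH^1}$, by Lemmas \ref{flux} and \ref{energy}.
\end{proof}

\subsection{The estimate on causal curves}
Let $\bK\le\infty$ be the least constant such that $\|f_\la\|_\C\le\bK\|f_\la\|_\cS$ for all $f$ and $\la$. Let
\[
\kappa=\sum_\la c_\la\min(\bK,\la^{1/2}),
\]
which is finite. We claim that if $\P\psi=0$, and $\psi[1]$ has frequency $\mu$ and $\bH^1$ norm one, then
\begin{equation}\label{claim}
\|\psi\|_\C\les1+\kappa .
\end{equation}
Granting this, Lemma \ref{linear}(a) gives $\|\psi\|_\C\les(1+\kappa)\|\psi[s]\|_{\bB^1}$ for all solutions and all $s$. Lemma \ref{duhamel} then gives $\bK\les1+\kappa$, so $\bK$ is finite. As $\kappa\les\ep\bK$, we conclude that $\bK\les1$ and $\kappa\les1$. Lemma \ref{duhamel} now proves Theorem \ref{dyadic}(i) for the $\C$ norm.

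To prove \eqref{claim}, fix a causal curve $\Up$. Put $t_0=-1$, and let $t_{j+1}$ be the first time after $t_j$ at which
\[
\inf_\om\big(u_\om(\Up(t_{j+1}))-u_\om(\Up(t_j))\big)=\mu^{-1},
\]
or $t_{j+1}=1$ if there is no such time. This divides $I$ into finitely many intervals $I_j$. On each of them some $u_\om\circ\Up$ increases by at most $2/\mu$. On each but the last, every $u_\om\circ\Up$ increases by at least $1/\mu$.

The shells $\Omega_j=\bigcup_{t\in I_j}S_{\Up(t)}$ satisfy
\begin{equation}\label{sep}
\operatorname{dist}(\Omega_j,\Omega_k)\gtrsim(|j-k|-1)/\mu .
\end{equation}
Indeed, let $q\in S_{\Up(t)}$ and $q'\in S_{\Up(t')}$ with $t\in I_j$, $t'\in I_k$ and $j<k$. Choose $\om$ so that $u_\om$ is constant on the generator from $\Up(t)$ to $q$. Then
\[
u_\om(q')\ge u_\om(\Up(t'))\ge u_\om(q)+(k-j-1)/\mu ,
\]
and $u_\om$ is uniformly Lipschitz.

Choose cutoffs $\zeta_j$ equal to $1$ near $\Omega_j$, supported within distance $1/\mu$ of it, with $|\nab^k\zeta_j|\les\mu^k$. By \eqref{sep} their supports have bounded overlap. Write $\psi[1]=(f,(1-\Delta)f')$, and let $\psi^j$ solve $\P\psi^j=0$ with
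\[
\psi^j[1]=\big(\zeta_jf,(1-\Delta)(\zeta_jf')\big).
\]
Bounded overlap gives $\sum_j\|\psi^j[1]\|_{\bH^\sigma}^2\les\mu^{2\sigma-2}$ for $\sigma=0$ and $\sigma=2$. Hence
\[
\|\psi^j_\la[1]\|_{\bH^1}\les\min(\la/\mu,\mu/\la)\,\varepsilon_j,\qquad \sum_j\varepsilon_j^2\les1 .
\]
The data of $\psi-\psi^j$ vanish near $\Omega_j$. So $|\psi-\psi^j|\les1$ on $\Up(I_j)$, by Proposition \ref{kirchhoff}. Let $m_\la=\min(\bK,(1+\la/\mu)^{1/2})$. Proposition \ref{slab}, the definition of $\bK$ and Lemma \ref{linear}(b) give
\[
\|\psi^j\circ\Up\|_{L^2(I_j)}\les\sum_\la m_\la\|\psi^j_\la\|_\cS\les(1+\kappa)\,\varepsilon_j .
\]
Therefore $\|\psi\circ\Up\|_{L^2(I)}^2\les\sum_j\big(|I_j|+(1+\kappa)^2\varepsilon_j^2\big)$. This is \eqref{claim}. \qed

\subsection{The logarithmic Strichartz estimate}
Let $S_p^\delta$ be the $\delta$-neighborhood of $S_p$ in $\Sigma_1$, and let $c$ be a small constant.

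\begin{lemma}\label{spheres}
If $p=(t,x)$ and $p'=(t',x')$ satisfy $t,t'\in I'$ and $|p-p'|\le c$, then for $\delta\le1$
\[
|S_p^\delta\cap S_{p'}^\delta|\les\frac{\delta^2}{|t-t'|+\delta}.
\]
\end{lemma}

\begin{proof}
Since $|S_p^\delta|\les\delta$, we may assume $\tau=t'-t\gg\delta$. By \eqref{conserved}, the spheres $S_{p+s\p_t}$ with $|s|\les\delta$ move with normal speed $\approx1$ and sweep out $S^\delta_p$. The same holds for $p'$. Let $n,n'$ be the outer unit normals of the two spheres. By the coarea formula it suffices to show, for these displaced vertices, that
\begin{equation}\label{leray}
\int_{S_p\cap S_{p'}}\frac{d\ell}{|n\times n'|}\les\frac1\tau\qquad\text{if }p'\notin C_p .
\end{equation}
Points with $n=n'$ occur only when $p'\in C_p$. They form a null set, since a timelike line meets $C_p$ at most once.

Let $x(\cdot,\om)$ parametrize $C_p$, and let $Z(\om)=x'-x(t',\om)$. Suppose $q=x(1,\om)$ lies on $S_{p'}$. Then $p$ and $p'$ lie on the past cone of $q$, on the generators with velocities $n$ and $n'$ at $q$. Lemma \ref{cones} for this cone gives
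\[
Z(\om)=(1-t')(n-n')+O(\ep|n-n'|).
\]
Hence $|n\times n'|\approx|n-n'|\approx|Z(\om)|\les c$. Since $n=\om+O(\ep)$ and $(n-n')\cdot n=\frac12|n-n'|^2$, we also get $|Z\cdot\om|\les(\ep+c)|Z|$.

Let $\om_0$ minimize $|Z|$, and take polar coordinates $(\vartheta,\varphi)$ about $\om_0$. The vector $Z(\om_0)$ is normal to $C_p\cap\Sigma_{t'}$, so $Z(\om_0)=\sigma(\om_0+O(\ep))$ for some $\sigma\in\R$. By Lemma \ref{cones}, $\tau|\om-\om_0|\les|Z(\om)|$ and
\[
Z(\om)=(\sigma+\tau)\om_0-\tau\om+O(\ep|Z(\om)|).
\]
At a point of intersection we project this onto $\om^\perp$ and find
\[
Z(\om)=-(\sigma+\tau)\sin\vartheta\;\p_\vartheta\om+O((\ep+c)|Z(\om)|).
\]
So $n'\cdot\p_\vartheta x(1,\om)=(n'-n)\cdot\p_\vartheta x(1,\om)$ has size $\approx|Z(\om)|$ and the fixed sign of $\sigma+\tau$. Each meridian of $S_p$ therefore crosses $S_{p'}$ always in the same direction, and hence at most once. The integral in \eqref{leray} is thus $\les\int|Z|^{-1}\sin\vartheta\,d\varphi\les\tau^{-1}$.
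\end{proof}

\begin{proof}[End of the proof of Theorem \ref{dyadic}]
Let $p(t)=(t,x(t))$ be measurable, with values in a cube of diameter $c$. Consider the operator $f\mapsto\delta^{-1}\int_{S^\delta_{p(t)}}f$. By Lemma \ref{spheres} its $TT^*$ kernel is $\les(|t-t'|+\delta)^{-1}$. So its norm from $L^2_x$ to $L^2_t$ is $\les(\log(2/\delta))^{1/2}$. If $f$ has frequencies $\les\La$, then $|f|\le|k_\La|*|f|$, and so
\[
\int_{S_p}|f|\les\sum_{\La^{-1}\le\delta\le1}(\La\delta)^{-10}\,\delta^{-1}\int_{S_p^\delta}|f|+\|f\|_{L^2},
\]
with $\delta$ dyadic. The shells belonging to one cube lie within a bounded distance of it, so we may sum over the cubes in $\ell^2$. With Proposition \ref{kirchhoff} we obtain
\[
\|\psi\|_{L^2_{I'}L^\infty_x}\les(\log\La)^{1/2}\|\psi[1]\|_{\bH^1}
\]
whenever $\P\psi=0$ and $\psi[1]$ has frequencies $\les\La^2$.

For a general solution, split $\psi[1]$ at frequency $\La^2$. The estimate just proved covers the low part. For the solution $\psi'$ with the high part as data, Bernstein's inequality and Lemma \ref{linear}(a) give
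\[
\|\psi'_{\le\La}\|_{L^\infty}\les\La\sum_\la\la^{-1/2}\|\psi'_\la\|_\cS\les\|\psi[1]\|_{\bH^1}.
\]
Together with Lemma \ref{energy} this proves (ii). The remaining case of (i) follows from (ii) and Lemma \ref{duhamel}, applied to the seminorm $\|P_{\le C\la}\,\cdot\,\|_{L^2_{I'}L^\infty_x}$.
\end{proof}

\appendix
\section{\bf The space $\X$}\label{appA}

We use three standard facts. The space $\B$ is an algebra contained in $L^\infty$. It multiplies $H^\sigma(\R^2)$ for $|\sigma|<1$. For a Hilbert space $H$ and $|s|<\frac12$,
\begin{equation}\label{haar}
\|f\|_{H^s(I;H)}^2\approx\sum_J|J|^{-2s}\|f_J\|_H^2 .
\end{equation}

\begin{lemma}\label{Xlemma}
\begin{enumerate}
\item[(a)] $\|f\|_{L^\infty_yL^2_t}\les\|f\|_\X$.
\item[(b)] $\|1_{\{t>s\}}f\|_\X\les\|f\|_\X$.
\item[(c)] $\A$ multiplies $\X$. It also multiplies $H^s(I;H^\sigma_\la)$ for $|s|<\frac12$ and $|\sigma|<1$, uniformly in $\la$.
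\item[(d)] $\int_{-1}^tf$ is $O(\|f\|_\X)$ in $\A$ and in $\X$, and $\|\int_{-1}^tff'\|_\X\les\|f\|_\X\|f'\|_\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Parseval's identity in $t$.

For (b), a coefficient with $s\notin J$ is either kept or deleted. The intervals containing $s$ form a chain, and on it the matrix of the cutoff is bounded by $\min(|J|/|J'|,|J'|/|J|)^{1/2}$. Apply Schur's test.

For (c), let $\Delta_n$ project onto the Haar functions with $|J|=2^{-n}$, so that $\|f\|_\X^2\approx\sum_n\|\Delta_nf\|_{L^2_t\B}^2$. For $n\ne n'$, subtract from $m\in\A$ its means on the intervals of the finer generation. This gives
\[
\|\Delta_{n'}(m\Delta_nf)\|_{L^2_t\B}\les2^{-\max(n,n')/2}\|m\|_\A\|\Delta_nf\|_{L^2_t\B},
\]
and Schur's test applies. Next, $\B$ multiplies $H^\sigma_\la$ uniformly. For $\sigma\ge0$ this holds because the norm is equivalent to $\|f\|_{H^\sigma}+\la^{\sigma/2}\|f\|_{L^2}$, and for $\sigma<0$ by duality. The same argument and \eqref{haar} then give the second claim.

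For (d), Parseval's identity and the Cauchy--Schwarz inequality give
\[
\Big\|\int_s^tf\Big\|_\B\le|t-s|^{1/2}\|f\|_\X,\qquad \Big\|\int_Iff'\Big\|_\B\les\|f\|_\X\|f'\|_\X .
\]
The first bound gives the first claim, since $C^{1/2}(I;\B)\subset\X$. Let $F=\int_{-1}^tff'$. By the second bound and (b), $F$ is bounded in $\B$, and its oscillation on $J$ is $\les\|f\|_\X\|1_Jf'\|_\X$. Hence $\|F_J\|_\B\les|J|^{1/2}\|f\|_\X\|1_Jf'\|_\X$. Splitting $1_Jf'$ into its mean and its Haar terms inside $J$, we find
\[
\sum_{|J|=2^{-n}}\|1_Jf'\|_\X^2\les\|f'\|_\X^2+\Big\|\sum_{n'<n}\Delta_{n'}f'\Big\|_{L^2_t\B}^2\les(n+2)\|f'\|_\X^2 .
\]
Since $\sum(n+2)2^{-n}<\infty$, the proof is complete.
\end{proof}

\section{\bf Proof of Theorem \ref{sharp}}\label{appB}

Write $x=(x_1,x')$. Take $f_1\in C_c^\infty(-1,1)$ with $f_1(0)=1$, and $f_2\in C_c^\infty(\R^2)$ equal to $1$ for $|x'|\le2$. Let
\[
\phi(0)=0,\qquad \p_t\phi(0)=\sum_{k=n}^{n'}\frac{f_1(2^kx_1)f_2(2^{k/2}x')}{k\log k},
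\]
where $n'$ is so large that $A=\sum_{k=n}^{n'}(k\log k)^{-1}\ge n$. The $k$th numerator has $L^2$ norm $\les2^{-k}$ and $H^2$ norm $\les2^k$. So its $P_\la$ projection has $H^1$ norm $\les\min(2^k/\la,\la/2^k)$. The sequence $(k\log k)^{-1}$ lies in $\ell^q$ for all $q>1$, and $\sum k(k\log k)^{-2}<\infty$. Hence the data tend to zero in all the stated norms as $n\to\infty$.

Let $T=1/A$, and suppose that a smooth solution exists on $[0,T]$. On the ball $|x-(T,0,0)|\le T$ we have $|x'|^2\le2x_1$, so the data are independent of $x'$ there. The derivatives $\p_{x'}\phi$ solve a linear wave equation, and therefore vanish in the backward cone over this ball. In that cone, $q=(\p_t-\p_1)\phi$ satisfies $(\p_t+\p_1)q=q^2$. Thus $q(t,t,0,0)=A/(1-At)$, which is unbounded as $t\to T$. This contradiction shows that the lifespan is at most $1/n$. \qed

\end{document}
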